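\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\BZ}{{\mathbb Z}}\nc{\BN}{{\mathbb N}}\nc{\BQ}{{\mathbb Q}}
\nc{\BC}{{\mathbb C}}\nc{\BF}{{\mathbb F}}\nc{\BM}{{\mathbb M}}
\nc{\CB}{{\mathcal B}}\nc{\CE}{{\mathcal E}}\nc{\CH}{{\mathcal H}}
\nc{\CK}{{\mathcal K}}\nc{\CM}{{\mathcal M}}\nc{\CN}{{\mathcal N}}
\nc{\CR}{{\mathcal R}}\nc{\CT}{{\mathcal T}}\nc{\CZ}{{\mathcal Z}}
\nc{\bO}{{\mathbf O}}\nc{\bK}{{\mathbf K}}\nc{\bv}{{\mathbf v}}
\nc{\sfl}{{\mathsf l}}\nc{\sfr}{{\mathsf r}}\nc{\fI}{{\mathfrak I}}
\nc{\Gr}{\on{Gr}}\nc{\End}{\on{End}}\nc{\Hom}{\on{Hom}}
\nc{\Rep}{\on{Rep}}\nc{\Wh}{\on{Wh}}\nc{\Frac}{\on{Frac}}\nc{\wt}{\on{wt}}
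\nc{\tR}{{\widetilde R}}\nc{\ha}{{\hat\alpha}}\nc{\ba}{{\bar\alpha}}
\nc{\bl}{{\bar\lambda}}

\begin{document}

\title[$K$-theory of affine Grassmannians and Whittaker reduction]
{Equivariant $K$-theory of affine Grassmannians and quantum Whittaker reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Fix an almost simple complex group $G$ with Langlands dual $\check G$, and put
$\bO=\BC[[t]]$. Bezrukavnikov, Finkelberg and Mirkovi\'c computed the
convolution rings $H^{G(\bO)}_\bullet(\Gr_G)$ and $K^{G(\bO)}(\Gr_G)$ of the
affine Grassmannian, together with the Poisson brackets coming from loop
rotation \cite[Theorems 2.12, 2.15]{bfm}. The spectrum of the first ring is the
universal centralizer of $\check G$, a hamiltonian reduction of $T^*\check G$.
The spectrum of the second one is an affine blow-up. For simply laced $G$ it is,
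up to isogeny, the group-group universal centralizer.

These theorems describe the loop rotation equivariant algebras to the first
order in the deformation parameter. In homology the description to all orders
was given in \cite{bf}, see also \cite{g}: the algebra is the two-sided
Whittaker reduction of differential operators on $\check G$. Finkelberg and
Tsymbaliuk conjectured the $K$-theoretic counterpart
\cite[Conjecture 3.17]{ft}. It says that the reduction of the algebra of
differential operators on a quantum group, with respect to a pair of
Sevostyanov's characters, is the spherical nil-DAHA. To our knowledge this has
remained open. In the non simply laced case the nil-DAHA in question comes from
a {\em twisted} affine Grassmannian, so the conjecture does not cover
$K^{G(\bO)\rtimes\mathbb G_m}(\Gr_G)$.

We prove this conjecture, with the conventions spelled out in
Remark~\ref{conventions}, and we extend it to $\Gr_G$ for every $G$. To a group
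$H$ with a diagram automorphism $\sigma$ we attach an algebra $U_\sigma$. It is
the quantum group of $H$ with one of its two Drinfeld pairings twisted by
$\sigma$; the motivation is the $\sigma$-twisted conjugation action of $H$ on
itself, cf.~\cite{mo}. Theorem~\ref{main} computes the two-sided Whittaker
reduction of the corresponding algebra of differential operators. For $\sigma=1$
the answer is the nil-DAHA of \cite{ft}. For simply laced $H$ it is the quantized
$K$-ring of $\Gr_G$, where $G$ is obtained from $H$ by folding. The theorem holds
for any pair of Coxeter elements, and over $\BZ[v^{\pm1/N}]$: no prime and no
cyclotomic polynomial is inverted.

\subsection{}
The additive proof relies on the Kazhdan filtration. We use a different idea.
The equivariant $K$-{\em cohomology} of the affine Grassmannian acts on the
reduction by cap products (Section~\ref{sL}). Classically this is the action of
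the universal centralizer on itself by translations. One matrix coefficient of
this action is an inverse Euler class (Section~\ref{sW}). This implies that the
translates of the Toda chart, where everything is explicit, cover the whole
reduction (Section~\ref{sT}). It also produces the classes of the torus fixed
points, and these generate the $K$-theory under the Demazure operators
(Section~\ref{sK}).

The $q$-difference Toda lattice is due to Etingof \cite{e} and Sevostyanov
\cite{s1}. Propositions~\ref{kostant} and~\ref{skryabin} are versions of the
theorems of Kostant and Skryabin; for the usual quantum groups such theorems were
proved by Sevostyanov \cite{s1,s2}. Our use of the powers of a Coxeter element is
inspired by \cite{hl}. An embedding of the quantized $K$-ring into a quantum
torus was constructed geometrically by Kato \cite{ka}, and for $GL_n$ it also
follows from the cluster structure of \cite{cw}. The $K$-cohomology ring itself
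was recently studied in \cite{lo}.

\section{Notations and statements of the results}

\subsection{Root data}
Let $H$ be a simply connected almost simple group with roots $\Phi$, weight
lattice $X$, simple roots $\alpha_i$ and fundamental weights $\omega_i$,
$i\in I$. The invariant form is normalized so that $d_\alpha=(\alpha,\alpha)/2$
equals $1$ for short roots. Let $\sigma$ be a diagram automorphism of order
$n\geq1$ such that $i$ and $\sigma i$ are never joined by an edge.

We write $\bar\nu$ for the average of $\nu\in X$ over $\sigma$, and $\ha$ for the
sum of the distinct roots in the $\sigma$-orbit of $\alpha$. The $\ha$ form a root
system with weight lattice $P=X^\sigma$. The $\ba$ form a root system with weight
lattice $Y=\{\bar\nu:\nu\in X\}$. Their common Weyl group $W$ contains $w_0$, and
is generated by the reflections
$s_\alpha\lambda=\lambda-d_\alpha^{-1}(\lambda,\alpha)\ha$ of $P_\BQ$.

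\subsection{Equivariant $K$-theory}
\label{Kth}
Put $A=\mathsf k[v^{\pm1/N}]$, where $\mathsf k$ is $\BZ$ or $\BC$, and $N$ is
fixed in~\ref{data}. Put $q=v^2$. Let $R=A[P]$, with the basis $e^\lambda$, and
let $\BF=\Frac R$. The algebra $\BF\rtimes Y$ consists of the difference operators
$\sum b_\nu\tau^\nu$, where
$\tau^\nu e^\lambda=q^{(\nu,\lambda)}e^\lambda\tau^\nu$. The group $W$ acts on it
by automorphisms.

For an {\em affine root} $a=(\ha,k)$, with $\alpha>0$ and $k\in\BZ$, we set
$$e^a=q^{kd_\alpha}e^\ha,\qquad s_a\nu=s_\alpha\nu+k\ba\quad(\nu\in Y).$$
The elements $1-e^a$ are squarefree and pairwise coprime. Let $\CK_T$ consist of
the operators whose coefficients have at most simple poles, only along the
divisors $e^a=1$, and such that $b_\nu+b_{s_a\nu}$ is regular along $e^a=1$.
We put $\CK=\CK_T^W$. It is an algebra containing $R^W$. Localization to the torus
fixed points gives it the following meaning, see \cite{kk}, \cite[\S6]{bfm},
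\cite[\S3]{ft}.

(i) Let $H$ be simply laced, and let $G$ have the root system $\{\ha\}$ and a
Cartan torus $T$. Every almost simple $G$ occurs: the types $B_r,C_r,F_4,G_2$ come
from $A_{2r-1},D_{r+1},E_6,D_4$. Then
$\CK=K^{G^{sc}(\bO)\rtimes\mathbb G_m}(\Gr_{G^{ad}})\otimes_{\BZ[q^{\pm1}]}A$.
This algebra is graded by the finite group $P/\sum\BZ\ha\times Y/\sum\BZ\ba$, and
$K^{G(\bO)\rtimes\mathbb G_m}(\Gr_G)\otimes A$ is the sum of the components with
degrees in $X^*(T)\times X_*(T)$.

(ii) Let $\sigma=1$. Then $\CK$ is the spherical nil-DAHA of $H$, that is, the
equivariant $K$-theory of a twisted affine Grassmannian
\cite[Corollary 3.8]{ft}.

For a dominant $\lambda\in Y$ let $S_\lambda$ be the set of $\nu\in Y$ such that
$\lambda-w\nu\in\sum\BN\ba_i$ for all $w\in W$. Finite unions of such sets are
called {\em saturated}. Let $\CH(S)$ be the ring of functions
$\varphi\colon S\to R$ such that $\varphi(\nu)\equiv\varphi(s_a\nu)$ modulo $1-e^a$
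whenever $\nu,s_a\nu\in S$. For saturated $S$ it is the equivariant $K$-cohomology
of a union of Schubert varieties. Put $\CH=\CH(Y)$. We need the following standard
facts \cite{kk,gkv,hhh}.

(K1) $\CK_T$ is the smallest left $R$-submodule of $\BF\rtimes Y$ which contains
$1$ and is stable under the left multiplications by $\tau^\nu$ and under the
Demazure operators $(1-e^\ha)^{-1}(1-s_\alpha)$.

(K2) For saturated $S$ the $R$-module $\CH(S)$ is free, is spanned by $\CH(S)^W$,
and is a quotient of $\CH$. Also, $R$ has a basis over $R^W$ containing $1$.

For a dominant $\lambda\in X$ define the Euler class
$$\varepsilon_\lambda=\prod_{\ha>0}\ \prod_{0\leq k<(\lambda,\ha)/d_\alpha}
(1-q^{kd_\alpha}e^\ha).$$
Its factors correspond to the $a$ with $s_a\bl\in S_\bl\setminus\{\bl\}$. So the
function $\pi_\lambda$, equal to $\varepsilon_\lambda$ at $\bl$ and to zero
elsewhere, lies in $\CH(S_\bl)$.

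\subsection{The twisted quantum group}
Let $\Lambda=\frac1\ell X$. Let $U$ be the quantum group of $H$ over $\Frac A$,
with the generators $E_i,F_i,K_\lambda$, $\lambda\in\Lambda$, and the conventions of
\cite{j}. We put $v_i=v^{d_{\alpha_i}}$ and $K_i=K_{\alpha_i}$. Let $\Rep$ consist
of the $A$-lattices, in the finite dimensional $U$-modules with weights in $X$,
which are graded by weights and stable under the divided powers. Among them are
the Weyl modules $V_\lambda$ and the dual Weyl modules $V^\lambda$. We denote the
extremal vectors by $\bv_{w\lambda}$, and the highest covector by $\xi_\lambda$.

Let $U^\pm$ be the De Concini--Procesi forms \cite{dp}. They are the lattices dual
to Lusztig's forms under the Drinfeld pairing, and they are spanned by the ordered
monomials in the rescaled root vectors, such as $(v_i-v_i^{-1})E_i$. We get the Hopf
$A$-algebras $B_+=U^+[K_\lambda]$ and $B_-=U^-[K'_\lambda]$, where $K'_\lambda$ is
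a new name for $K_{-\lambda}$. Their pairing is $A$-valued, with
$(K_\lambda,K'_\mu)=v^{(\lambda,\mu)}$ and
$(E_i,F_j)=-\delta_{ij}/(v_i-v_i^{-1})$. We multiply in $B_-\otimes B_+$ by the rule
$$xy=\sum(x_{(1)},y_{(1)})\,y_{(2)}x_{(2)}\,(\sigma x_{(3)},Sy_{(3)}),
\qquad x\in B_+,\ y\in B_-.$$
This product is associative, being a twist of a bialgebra by two cocycles, one on
each side, cf.~\cite{dt}. Explicitly,
\begin{equation}
\label{rel}
\begin{gathered}
K_\lambda F_j=v^{-(\sigma\lambda,\alpha_j)}F_jK_\lambda,\qquad
K'_\mu E_i=v^{-(\mu,\alpha_i)}E_iK'_\mu,\\
K_\lambda K'_\mu=v^{(\lambda-\sigma\lambda,\mu)}K'_\mu K_\lambda,\qquad
[E_i,F_j]=\frac{\delta_{\sigma i,j}K_i-\delta_{ij}K'_i}{v_i-v_i^{-1}}.
\end{gathered}
\end{equation}
We define $U_\sigma$ as the quotient by the central elements
$K_\lambda K'_\lambda-1$, $\lambda\in\Lambda^\sigma$. For $\sigma=1$ it is an
integral form of $U$. In general $U_\sigma=U^-\otimes U^0\otimes U^+$, where $U^0$
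is spanned by the {\em Cartan monomials} $K_\lambda K'_\mu$. The ring
$\tR=A[K_\lambda:\lambda\in\Lambda^\sigma]$ is central in $U^0$. We embed $R$ into
$\tR$ by $e^\lambda=v^{(2\rho,\lambda)}K_{2\lambda}$.

The coproducts of $B_\pm$ combine into a coaction
$\delta\colon U_\sigma\to U\otimes U_\sigma$:
\begin{gather*}
\delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad
\delta F_i=F_i\otimes K'_i+1\otimes F_i,\\
\delta K_\lambda=K_\lambda\otimes K_\lambda,\qquad
\delta K'_\lambda=K_{-\lambda}\otimes K'_\lambda.
\end{gather*}
For $V\in\Rep$ it gives a homomorphism
$\delta_V\colon U_\sigma\to\End V\otimes U_\sigma$. Thus left $U_\sigma$-modules can
be tensored with $V$, and right ones with $V^*$. For $\mu\in X$ let $\psi_\mu$ be
the automorphism $(\mu\otimes1)\delta$ of $B_\pm$. On $R$ it is $\tau^{\bar\mu}$.

The formulas $E_i\mapsto F_iK'_{-\alpha_i}$, $F_i\mapsto K_i^{-1}E_i$,
$K_\lambda\leftrightarrow K'_{-\lambda}$ define an anti-isomorphism
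$\iota\colon U_{\sigma^{-1}}\to U_\sigma$ compatible with $\delta$. It turns each
statement about left modules into a {\em mirror} statement about right modules.

\subsection{Whittaker data}
\label{data}
Choose an ordered set $J\subset I$ of representatives of the $\sigma$-orbits, that
is, a twisted Coxeter element. We abbreviate $\{\alpha_j:j\in J\}$ to $\alpha_J$.
Choose a linear map $\gamma$ from the root lattice to $\Lambda$ such that
$$(\gamma\alpha_i,\alpha_j)-(\gamma\alpha_j,\alpha_i)=(\alpha_i,\alpha_j)
\qquad\text{for $i<j$ in $J$}.$$
Let $\CN_+\subset B_+$ be generated by the spaces $U^+_\beta K_{\gamma\beta}$ and by
the $K_\zeta$ with $\zeta\perp\alpha_J$. It contains the elements
$e_i=(v_i-v_i^{-1})E_iK_{\gamma\alpha_i}$. Given units $\chi_j\in A^\times$, $j\in J$,
there is a character $\chi_+\colon\CN_+\to A$ with
$$\chi_+(e_j)=\chi_j\ \ (j\in J),\qquad\chi_+(e_i)=0\ \ (i\notin J),\qquad
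\chi_+(K_\zeta)=1.$$
It is Sevostyanov's character \cite{s1} for the Levi subgroup given by $J$. It is
also a form of Feigin's homomorphism \cite{be}, which describes it as follows.

(F) For $\beta=\sum_{j\in J}b_j\alpha_j$ the functional
$x\mapsto\chi_+(xK_{\gamma\beta})$ on $U^+_\beta$ is a unit times the pairing with
$F^{(\beta)}=\prod_jF_j^{(b_j)}$. The order of the factors does not depend on
$\beta$. For the other $\beta$ this functional vanishes.

Conjugation by a Cartan monomial multiplies the $e_j$, $j\in J$, and the $K_\zeta$
by powers of $v$. We have $X_\BQ=\BQ\alpha_J\oplus(1-\sigma)X_\BQ$. Hence,
by~\eqref{rel}, these $|I|$ exponents can be prescribed arbitrarily if rational
weights are allowed in $K_\lambda K'_\mu$. Counting ranks, we see that they determine
the monomial up to the $K_\zeta$. We take $\ell$ so divisible that for each
$\mu\in X$ there is a Cartan monomial $k_\mu$ with
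$$k_\mu xk_\mu^{-1}=\psi_\mu(x)\qquad\text{for }x=e_j\ (j\in J)
\text{ and }x=K_\zeta\ (\zeta\perp\alpha_J).$$
If $\sigma=1$, any order admits a $\gamma$ with $\gamma\alpha_j\in\BZ\alpha_j$, and
then $\ell=1$ will do. We take any $N$ with $(\Lambda,\Lambda)\subset\frac1N\BZ$.

We also choose, independently, such a datum for $\sigma^{-1}$. We denote its image
under $\iota$ by $\CN_-,\chi_-,k'_\mu$. Put $\fI_\pm=\ker\chi_\pm$, and
$$Q=U_\sigma/U_\sigma\fI_+,\qquad Q'=U_\sigma/\fI_-U_\sigma.$$
Since $U_\sigma=\CN_-\otimes\tR\otimes\CN_+$, we have
$U_\sigma/(\fI_-U_\sigma+U_\sigma\fI_+)=\tR$.

\subsection{Differential operators and their reduction}
Let $D\subset\End_A(U_\sigma)$ be the algebra generated by the left and right
multiplications $\sfl_x,\sfr_x$, $x\in U_\sigma$, and by the operators
$\partial_f=(f\otimes1)\delta$, where $f$ is a matrix coefficient of some $V\in\Rep$.
It is spanned by the {\em coefficients}
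$$[\xi,p]\colon x\mapsto\xi\,\delta_V(x)\,p,\qquad
\xi\in V^*\otimes U_\sigma,\ p\in V\otimes U_\sigma.$$
Indeed, the composition of coefficients of $V$ and $V'$ is a coefficient of
$V'\otimes V$:
\begin{equation}
\label{comp}
[\xi,p]\circ[\xi',p']=[\xi\,\delta_V(\xi'),\ \delta_V(p')\,p].
\end{equation}
Put $\fI=\sfl(\fI_-)+\sfr(\fI_+)$. The {\em Whittaker reduction} of $D$ is the algebra
$$\CT=\End_D(\CM)=\{d\in\CM:d\fI=0\},\qquad\text{where }\CM=D/\fI D.$$
It acts on $U_\sigma/\fI(U_\sigma)=\tR$, and the center of $U_\sigma$ maps to it by
$z\mapsto\sfl_z=\sfr_z$.

\begin{prop}
\label{center}
There is a central subalgebra $Z\subset U_\sigma$ which the projection to $U^0$ maps
isomorphically onto $R^W$. The $Z$-module $U_\sigma$ is free.
\end{prop}

We identify $Z$ with $R^W$. The subscripts $R$ and $\BF$ denote the extension of
scalars from $Z$. For $D$, $\CM$ and $\CT$ they refer to the left action of $Z$.

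\begin{thm}
\label{main}
a) For any $\CN_-,\chi_-,J,\gamma$ there are units $\chi_j\in A^\times$ for which we
have an isomorphism of $A$-algebras $\CT\simeq\CK$, equal to the identity on $R^W$.
For arbitrary units $\chi_j$ the same holds after adjoining to $A$ roots of finitely
many of its units.

b) The algebra $\CT$ acts faithfully on $\tR$, by $q$-difference operators.

c) The $Z$-modules $Q$ and $Q'$ are flat, and
$\CM\simeq\CT\otimes_ZQ'\otimes_ZQ$.
\end{thm}

In view of \ref{Kth}(i) and (ii) we obtain the following.

\begin{cor}
\label{corol}
Let the characters be normalized as in Theorem~\ref{main}a).

a) For every almost simple $G$ the convolution algebra
$K^{G^{sc}(\bO)\rtimes\mathbb G_m}(\Gr_{G^{ad}})\otimes A$ is the Whittaker reduction
$\CT$ attached to the simply laced pair $(H,\sigma)$ of~\ref{Kth}(i). The algebra
$K^{G(\bO)\rtimes\mathbb G_m}(\Gr_G)\otimes A$ is the subalgebra of invariants of a
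finite diagonalizable group scheme acting on $\CT$.

b) For every $H$ and $\sigma=1$ the Whittaker reduction $\CT$ is the spherical nil-DAHA
of $H$.
\end{cor}

\begin{rem}
\label{conventions}
Let $\sigma=1$. By transposition, $D^{op}$ is the algebra of operators on the quantum
function algebra $\mathcal O_v(H)$ generated by the multiplications and by both regular
actions of $U_1$. Its hamiltonian reduction by the usual left ideal is $\CT^{op}$, and
$\CK^{op}\simeq\CK$ by the inversion in the loop group. The operators by which $Z$ acts
on $\tR$ are transposed to the Toda hamiltonians of \cite{e,s1}.

Thus Corollary~\ref{corol}b) is the conjecture of \cite{ft}, with these conventions.
The algebra of differential operators contains both copies of the quantum group, and not
only their ad-finite parts. The integral form is the one of \cite{dp}. The Cartan part
contains the $k_\mu$, and the characters are suitably normalized. One may also take both
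Whittaker subalgebras in the same Borel subalgebra. Indeed, Lusztig's operator $T_{w_0}$
of one regular action commutes with the other action. It normalizes $D^{op}$, since its
coproduct differs from $T_{w_0}\otimes T_{w_0}$ by a quasi-$R$-matrix, and it exchanges
the two kinds of Whittaker data.

The invariants in the definition of $\CT$ are taken over $A$. We make no claim about the
invariants taken after specializing $v$ to a root of unity.
\end{rem}

\section{Calculations in rank 1}

This section is only an illustration. Let $H=SL_2$, $\gamma=0$, $K=K_\alpha$. Let $\chi$
be the product of the values of $\chi_+$ on $(v-v^{-1})E$ and of $\chi_-$ on
$(v-v^{-1})FK$. Put $x=\psi_\omega$, so that $xK=vKx$ as operators on $\tR$. The Casimir
element $vK+v^{-1}K^{-1}+(v-v^{-1})^2FE$ acts by the Toda hamiltonian
$$z=vK+v^{-1}K^{-1}+\chi K^{-1}x^{-2}.$$
The elements $\langle\omega,1\rangle$ and $\langle\omega,M_\omega\rangle$ of $\CT$, defined
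in~\ref{adm}, act by $b=Kx$ and $c=x$. We have
$$cb=vbc,\qquad zbc=b^2+v^{-1}c^2+v^{-2}\chi.$$
For $v=\chi=1$ this is the equation of the universal centralizer found in \cite[3.1]{bfm}.

Furthermore, $cz=v^{-1}zc+(v^2-1)b$ and $bz=vzb+(v^{-2}-1)c$. So the elements
$t_\pm=c-ve^{\pm\omega}b$ of $\CT_R$ satisfy $t_\pm z=\tau^{\pm\omega}(z)t_\pm$. With the rule
$t_\pm e^\omega=v^{\pm1}e^\omega t_\pm$ we find $t_+t_-=-v^{-1}\chi$. Thus the normalization of
Theorem~\ref{main}a) is $\chi=-v$. Then $t_\pm=\tau^{\pm\omega}$, and
$$b=\frac{1}{v(e^\omega-e^{-\omega})}(\tau^{-\omega}-\tau^\omega),\qquad
c=\frac{1}{e^\omega-e^{-\omega}}(e^\omega\tau^{-\omega}-e^{-\omega}\tau^\omega).$$
Up to units, these are the classes of two line bundles on the minuscule orbit
$\mathbb P^1\subset\Gr_{PGL_2}$.

\section{The $L$-operator and $K$-cohomology}
\label{sL}

Here we prove Proposition~\ref{center} and construct the action of $\CH$. The sign $\doteq$
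means equality up to a unit of $A$.

\subsection{Morphisms}
\label{mor}
The weight of $x\in U_\sigma$ is defined by $K'_\mu xK'_{-\mu}=v^{-(\mu,\wt x)}x$. For
$\lambda\in X$ put $M_\lambda=K_{-\lambda}K'_{\sigma\lambda}$. It has weight
$\sigma\lambda-\lambda$, and $M_\lambda\doteq e^{-\lambda}$ for $\lambda\in P$. An {\em even
monomial} is a product $yM_\lambda x$ with $y\in U^-_{-\beta'}K'_{-\beta'}$ and
$x\in U^+_\beta$. By~\eqref{rel} the even monomials span a subalgebra $U^{ev}$. It is the
neutral component of a grading of $U_\sigma$ by the Cartan monomials modulo the $M_\lambda$.
We have $\delta(U^{ev})\subset U\otimes U^{ev}$.

A {\em morphism} $V\rightsquigarrow V'$ is an element $\mathsf a\in\Hom(V,V')\otimes U^{ev}$
such that $\mathsf a\delta_V(x)=\delta_{V'}(x)\mathsf a$ for all $x\in U_\sigma$. It satisfies
$[\xi\mathsf a,p]=[\xi,\mathsf ap]$. The $U$-linear maps are morphisms. A morphism $\mathsf a$
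gives the morphisms $1\otimes\mathsf a\colon V''\otimes V\rightsquigarrow V''\otimes V'$ and
$\delta_{V''}(\mathsf a)\colon V\otimes V''\rightsquigarrow V'\otimes V''$.

Let $\Theta=\sum y_s\otimes x_s$ be the quasi-$R$-matrix of \cite[7.1]{j}, with $y_s$ negative
and $x_s$ positive, and let $\Theta'=\sum x_s\otimes y_s$. Let $\bK=\sum1_\nu\otimes K_\nu$ and
$\bK'=\sum1_\nu\otimes K'_\nu$, where $1_\nu$ is the projector to the weight space $V[\nu]$.
All four are invertible elements of $\End V\otimes U_\sigma$. Let $\sigma\colon V\to V^\sigma$ be
the tautological $\sigma$-semilinear bijection. Put
$$L=L_V=\bK'^{-1}\Theta'^{-1}\,\sigma\,\bK\,\Theta^{-1}.$$

\begin{lem}
$L$ is an invertible morphism $V\rightsquigarrow V^\sigma$.
\end{lem}

\begin{proof}
The entries of $L^{\pm1}$ are even by inspection. The commutator of $F_j$ with an element of
$U^+$, or of $E_i$ with an element of $U^-$, is a sum of two skew derivatives \cite[6.17]{j}.
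One comes with $K$ and the other with $K'$, and $\sigma$ only changes the index in the first
one. So the proof of \cite[Lemma 7.1]{j} gives
\begin{align*}
\delta(E_i)\,\Theta&=\Theta\,(E_i\otimes1+K_i^{-1}\otimes E_i),\\
\delta(F_{\sigma i})\,\Theta&=\Theta\,(1\otimes F_{\sigma i}+F_i\otimes K_i),\\
(1\otimes E_i+E_{\sigma i}\otimes K_i)\,\Theta'&=\Theta'\,(1\otimes E_i+E_i\otimes K'_i),\\
(F_i\otimes1+K_i^{-1}\otimes F_i)\,\Theta'&=\Theta'\,(F_i\otimes1+K_i\otimes F_i).
\end{align*}
By these formulas and~\eqref{rel}, the conjugations by $\sigma\bK\Theta^{-1}$ and by
$\Theta'\bK'$ take $\delta$ to one and the same homomorphism, namely
\begin{gather*}
E_i\mapsto1\otimes E_i+E_{\sigma i}\otimes K_i,\qquad
F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i,\\
K_\lambda\mapsto K_{\sigma\lambda}\otimes K_\lambda,\qquad
K'_\lambda\mapsto K_{-\lambda}\otimes K'_\lambda.\qedhere
\end{gather*}
\end{proof}

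Let $\CE$ be a left $U_\sigma$-module. We write $\Wh(\CE)$ for the {\em Whittaker vectors},
those killed by $\fI_+$. A vector is {\em singular} if it is killed by all $U^+_\beta$,
$\beta>0$. Put $\ol\CE=\CE/\sum_{\beta>0}U^-_{-\beta}\CE$. For $m\in V\otimes\CE$ let
$\ol m=\sum\ol m_\nu$ be its image in $\bigoplus_\nu V[\nu]\otimes\ol\CE$.

\begin{lem}
\label{Lformula}
Let $V$ be a lattice in an irreducible $U$-module, and let $m\in\Wh(V\otimes\CE)$. Then
\begin{align*}
\ol{Lm}&=\sum_{\nu,\beta}*\,\bigl(\sigma\tilde F^{(\beta)}\otimes
M_{\beta-\nu}K_{-\gamma\beta}\bigr)\,\ol m_\nu,\\
\ol{L^{-1}m}&=\sum_{\nu,\beta}*\,\bigl(F^{(\beta)}\sigma^{-1}\otimes
M_{\sigma^{-1}\nu}K_{-\gamma\beta}\bigr)\,\ol m_\nu.
\end{align*}
Here $\beta\in\BN\alpha_J$, the stars are units of $A$ independent of $m$, and
$\tilde F^{(\beta)}$ is $F^{(\beta)}$ with the order of the factors reversed. For a singular
$m$ the same formulas hold with $\beta=0$ only.
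\end{lem}

\begin{proof}
The element $\CR=\bK\Theta^{-1}=\sum a_s\otimes b_s$, with $b_s\in B_+$, is the usual
$R$-matrix. For $b\in B_+$ we have $1\otimes b=\sum(Sb_{(1)}\otimes1)\Delta(b_{(2)})$. Combining
this with $(1\otimes\Delta)\CR=\CR_{13}\CR_{12}$, and doing the same for $\Delta^{op}$, we get
$$\CR=\sum(a_s\mathsf u\otimes1)\Delta(b_s),\qquad
\CR^{-1}=\sum(S(a_s)\mathsf u^{-1}\otimes1)\Delta^{op}(b_s).$$
Here $\mathsf u=\sum a_sS(b_s)$ is the antipode of the Drinfeld element. It acts on each weight
space of $V$ by a power of $v$. For $x\in U^+_\beta$ we have
$\Delta(x)m\doteq\chi_+(xK_{\gamma\beta})\Delta(K_{-\gamma\beta})m$. So (F) computes $\CR m$.
Since $\Theta'$ acts trivially on $V^\sigma\otimes\ol\CE$, the first formula follows. For the
second one, apply $\CR^{-1}$ to $\sigma^{-1}\Theta'\bK'm$, which is a Whittaker vector for
$\Delta^{op}$. For a singular $m$ the terms with $\beta>0$ vanish.
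\end{proof}

\subsection{Proof of Proposition~\ref{center}}
For a dominant $\lambda\in P$ identify $V_\lambda^\sigma$ with $V_\lambda$ so that
$\sigma\bv_\lambda=\bv_\lambda$. Put $z_\lambda=(\on{tr}\otimes1)(K_{2\rho}L_{V_\lambda})$, where
$K_{2\rho}$ acts on $V_\lambda$. This quantum trace is a morphism from the trivial module to
itself, so it is central and even. It equals
$\sum_{\nu\in P}\on{tr}(\sigma|V_\lambda[\nu])e^\nu$ plus terms in
$U^-_{-\beta'}U^0U^+_\beta$ with $\bar\beta=\bar\beta'>0$. The traces can be computed at $v=1$,
so the sum is $W$-invariant. Its leading term is $e^\lambda$. Let $\varpi_j$, $j\in J$, be the
fundamental weights of $P$. Then $Z=A[z_{\varpi_j}]$ projects isomorphically onto $R^W$.

The freeness is proved by looking at the leading terms, cf.~\cite{jl}. Fix a reduced word
$(i_1,i_2,\dots)$ for $w_0$. Order the PBW monomials of $U^-\otimes U^+$ by height, and then
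lexicographically. By the Levendorskii--Soibelman relations \cite{dp}, $\on{gr}U_\sigma$ is a
skew polynomial ring over $U^0$ in the root vectors. The terms of maximal height in $z_\lambda$
come from going from the highest weight to the lowest one and back. Expand $\Theta^{-1}$ and
$\Theta'^{-1}$ as products over the positive roots \cite[8.30]{j}. The largest PBW monomial in
the divided powers which joins these two weights passes through extremal weights only. Its
matrix coefficient is a unit. Its $k$-th exponent is the coefficient of $\omega_{i_k}$ in
$-w_0\lambda$ for $\Theta^{-1}$, and in $\lambda$ for $\Theta'^{-1}$. Hence, up to invertible
elements of $U^0$, the leading terms of the $z_{\varpi_j}$ are products over pairwise disjoint
nonempty sets of root vectors. The monomials divisible by none of these products form a basis
of $U_\sigma$ over $Z$. \qed

\subsection{Spectral projectors}
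\label{proj}
Let $\BM=U^-\otimes U^0$ be the universal Verma module. An element $z\in Z$ acts on it by the
right multiplication by $z\in R^W$. On a singular vector of average weight $-\bar\beta$ it also
acts by $\tau^{-\bar\beta}z$. Hence all the singular vectors lie in $U^0$. The same argument
applies to $\BM\otimes_{U^0}\ol Q$. It follows that the Shapovalov matrices are invertible over
the skew field of fractions of $U^0$, and so $U_\sigma$ acts faithfully on $\BM$. In particular, a
central element is determined by its projection to $U^0$, so $\iota$ preserves $Z$.

Filter $V\otimes\BM$ by the submodules generated by the vectors $\bv\otimes1$, according to the
average weight $\nu$ of $\bv$. Then $\delta(z)$ acts on the $\nu$-th subquotient by $\tau^\nu z$.
So the filtration splits over $\BF$, and $V\otimes\BM\otimes_R\BF$ is generated by singular
vectors. A singular vector $m$ is determined by $\ol m$, because its term of lowest height in
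$U^-$ is made of singular vectors of $\BM$. By Lemma~\ref{Lformula}, applied to the irreducible
constituents of $V$, the operators $\delta(z)$ and $L^n$ multiply $\ol m_\nu$ by
$\tau^{\bar\nu}z$ and by an element of $A^\times e^{n\bar\nu}$.

Let $\CZ_V$ be the commutative $Z$-algebra of morphisms generated by $\delta_V(Z)$ and $L^n$. By
faithfulness it embeds into a product of copies of $R$. Since $R\otimes_Z\BF=\prod_W\BF$, the
algebra $\CZ_V\otimes_Z\BF$ is a product of copies of $\BF$. It contains orthogonal idempotents
$p_\nu$, indexed by the averages $\nu\in Y$ of the weights of $V$, such that
$$\sum p_\nu=1,\qquad\delta_V(z)p_\nu=\tau^\nu(z)p_\nu,\qquad w(p_\nu)=p_{w\nu},$$
and the eigenvalues of $L^n$ on $p_\nu$ lie in $A^\times e^{n\nu}$.

\begin{prop}
\label{cap}
Let $S$ contain the averages of the weights of $V$, and let $\varphi\in\CH(S)$. Then
$\varphi_V=\sum\varphi(\nu)p_\nu$ is an $R$-linear combination of morphisms
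$V\rightsquigarrow V$. If $\varphi$ is $W$-invariant, then $\varphi_V$ is a morphism.
\end{prop}

\begin{proof}
We may assume that the weights of $V$ lie in one coset of the root lattice. The $R$-module
$\End V\otimes U_\sigma\otimes_ZR$ is free. So it suffices to show that
$\varphi_V\in\CZ_V\otimes_ZR_{\mathfrak p}$ for every prime $\mathfrak p\subset R$ of height one.

Suppose $\mathfrak p\cap A\neq0$. Then the eigenvalues of $L^n$ belonging to different $\nu$
remain distinct modulo $\mathfrak p$. So each $p_\nu$ lies in $R_{\mathfrak p}[L^n]$.

Suppose $\mathfrak p\cap A=0$, and let $t\in\on{Spec}R$ be the corresponding point. For
$\nu\neq\nu'$ the homomorphisms $\tau^\nu,\tau^{\nu'}\colon Z\to R$ agree modulo $\mathfrak p$ iff
$tq^\nu=w(tq^{\nu'})$ for some $w\in W$. In this case $w\neq1$, and $t^{-1}w(t)$ is constant on a
hypersurface. So $w$ is a reflection $s_\alpha$. Evaluating the characters $e^\lambda$, we find
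that $\nu=s_a\nu'$ for the unique affine root $a$ with $1-e^a\in\mathfrak p$. By the Chinese
remainder theorem, $\CZ_V\otimes_ZR_{\mathfrak p}$ contains $p_\nu+p_{\nu'}$ for each such pair,
and $p_\nu$ for every other $\nu$.

It remains to obtain $(1-e^a)p_\nu$ for a pair. Modulo $\mathfrak p^2$, the difference
$\tau^\nu z-\tau^{\nu'}z$ is $\pm(1-e^a)$ times the derivative of $z$ at $tq^\nu$ along the coroot
of $\ha$. No root takes the value $1$ at $tq^\nu$, since $\nu\neq\nu'$. So
$\on{Spec}R\to\on{Spec}R^W$ is \'etale there, and the derivative is nonzero for some $z$. Then
$(\delta_V(z)-\tau^{\nu'}z)(p_\nu+p_{\nu'})$ is a unit of $R_{\mathfrak p}$ times $(1-e^a)p_\nu$.
\end{proof}

\section{Whittaker vectors and Euler classes}
\label{sW}

This section describes the $Z$-modules $\kappa(V)=\Wh(V\otimes Q)=\Hom_{U_\sigma}(Q,V\otimes Q)$,
where $Z$ acts on the factor $Q$. The mirror statements hold for the modules $\kappa'(V)$ of
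Whittaker vectors in $V^*\otimes Q'$. The basic examples are
$u_\lambda=\bv_\lambda\otimes k_\lambda$ and $u'_\lambda=\xi_\lambda\otimes k'_\lambda$.

\begin{lem}
\label{lattice}
Let $\lambda,\mu\in X$, $\beta\in\BZ\alpha_J$, and $\eta=\beta+\sigma\lambda-\lambda$. Then in $Q$
we have
$$M_\lambda K_{-\gamma\beta}k_\mu\doteq M_{\theta(\lambda,\beta)}k_{\mu-\eta},$$
where $\theta(\lambda,\beta)\in P$ is additive in $(\lambda,\beta)$, and
$\theta(\lambda,0)=\lambda$ for $\lambda\in P$.
\end{lem}

\begin{proof}
Conjugation by $M_\lambda K_{-\gamma\beta}k_\eta$ multiplies $K_\zeta$, $\zeta\perp\alpha_J$, by $v$
to the power $(\zeta,\lambda-\sigma\lambda+\eta)=0$. It multiplies $e_j$ by $v$ to the power
$$-2(\lambda,\alpha_j)+(\beta,\alpha_j)+(\beta,\gamma\alpha_j)-(\gamma\beta,\alpha_j).$$
By the choice of $\gamma$ this number lies in $2d_{\alpha_j}\BZ$. So it equals
$-2(\theta,\alpha_j)$, for all $j\in J$, for a unique $\theta\in P$. These are the exponents of
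the conjugation by $M_\theta$, and they determine a Cartan monomial up to the $K_\zeta$.
\end{proof}

\subsection{Triangularity}
\label{triang}
The module $\ol Q$ is free over $\tR$. The invariants of the $K_\zeta$ in it are $\tR\cdot1$. Hence
$\ol m_\nu\in V[\nu]\otimes k_\nu\tR$ for $m\in\kappa(V)$. The map $\Wh(Q)\to\tR$,
$z'\mapsto\ol{z'}$, is injective. Indeed, the term of lowest height of a Whittaker vector is
singular in $\BM\otimes_{U^0}\ol Q$.

An element $z'\in\Wh(Q)=\End(Q)$ acts on $\kappa(V)$ by $m\mapsto m\circ z'=\delta(\tilde z')m$,
where $\tilde z'\in U^-U^0$ is a lift of $z'$. On $\ol m$ this is an $\tR$-linear operator. It
multiplies $\ol m_\nu$ by $\psi_\nu(\ol{z'})$, and adds terms of lower weight. Taking $z'\in Z$
we see the following. The vectors $\ol{p_\nu m}$, and their linear combinations, have components
only in the weights of average $\leq\nu$. They are determined by the components of average $\nu$.

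Let $\lambda\in X$ be dominant and $V=V_\lambda$. Write the lowest component of
$\ol{p_\nu u_\lambda}$ as $c_\nu\,\bv_{w_0\lambda}\otimes k_{w_0\lambda}$. Since $p_\nu$ is a
polynomial in $L^n$, Lemmas~\ref{Lformula} and~\ref{lattice} show that $c_\nu\in\BF$.

\begin{prop}
\label{euler}
The product $\varepsilon_\lambda c_\bl$ is a unit of $R$.
\end{prop}

\begin{proof}
By Proposition~\ref{cap} for $\pi_\lambda$, this product lies in $\tR\cap\BF=R$. Order $P_\BQ$ by
a generic linear function which is positive on the $\ba_j$. Then every nonzero $f\in\BF$ has a
top exponent $\deg^+f$ and a bottom exponent $\deg^-f$. We compute them for $c_\bl$.

The operator $L^n$ multiplies $\ol{p_\bl u_\lambda}$ by a scalar $\epsilon\doteq e^{n\bl}$. Its
eigenvalues on the other $p_\nu$ have smaller exponents. So for $k\gg0$ the top term of $c_\bl$
is the top term of the lowest component of $\epsilon^{-k}\ol{L^{nk}u_\lambda}$. Likewise, its bottom
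term is the bottom term of the lowest component of $\epsilon^k\ol{L^{-nk}u_\lambda}$.

By Lemma~\ref{Lformula}, these components are sums over the paths of weights going from $\lambda$
to $w_0\lambda$ in $nk$ steps. In the notation of Lemma~\ref{lattice}, the difference between
$\theta$ and the average of its first argument vanishes when $\eta=0$. So it equals $g(\eta)$ for
a linear map $g\colon X_\BQ\to P_\BQ$. Hence a step from $\nu$ to $\nu'$ contributes the monomial
$$e^{\bar\nu'-g(\nu-\nu')}\ \text{ for }L,\qquad e^{-\bar\nu-g(\nu-\nu')}\ \text{ for }L^{-1}.$$
Along every path the terms with $g$ add up to $-g_0$, where $g_0=g(\lambda-w_0\lambda)$.

Let $\mathsf c$ be the product of the simple reflections of $H$ indexed by $J$, in the order of the
factors of $\tilde F^{(\beta)}$. Put $\mathsf w=\sigma\mathsf c$. For $s\geq0$ define the weight
$\nu_s^\pm$ as follows: apply the letters of $\mathsf w^{\pm s}$ to $w_0\lambda$ one at a time, and
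skip any reflection which would lower the weight. For large $s$ it is dominant, with average $\bl$.
The lowest covector, composed with $s$ steps of $L^{\mp1}$, lies in the Demazure module with the
extremal weight $\nu_s^\pm$. So a path with a nonzero contribution has a weight $\leq\nu_s^\pm$ at
$s$ steps before its end. The path with equality for all $s$ runs through extremal vectors, and its
coefficient is a unit. Therefore the top coefficient of $c_\bl$ is a unit of $A$, and
$$\deg^+c_\bl=-g_0-\sum_{s\geq0}(\bl-\bar\nu_s^-),\qquad
\deg^-c_\bl=-g_0+\sum_{s\geq1}(\bl-\bar\nu_s^+).$$

Let $h$ be the order of $\mathsf w$. Recall that $h|J|=|\Phi|$, and that $1$ is not an eigenvalue of
$\mathsf w$ \cite[\S7]{sp}. We claim that
\begin{equation}
\label{width}
\deg^-c_\bl-\deg^+c_\bl=h\bl.
\end{equation}
The weight $\nu_s^\pm$ is obtained from $w_0\lambda$ by a Demazure product independent of $\lambda$.
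So both sides are linear in $\lambda$, and we may assume that $\lambda$ is fundamental. Then there
are $k_\pm\geq1$ with $k_++k_-=h$, such that no letter of $\mathsf w^{\pm k_\pm}$ lowers the weight,
and $\mathsf w^{\pm k_\pm}w_0\lambda$ is dominant. For $\sigma=1$ this is
\cite[Propositions 1.3, 1.7]{yz}. For $\sigma\neq1$ the characteristic polynomial of $\mathsf w$ is
$x^{2r-1}+1$, $x^{r+1}+1$, $x^6-x^3+1$, $x^4-x^2+1$ in the types $A_{2r-1},D_{r+1},E_6,D_4$
of~\ref{Kth}(i), see \cite{sp}. Thus $\mathsf w^{h/2}=-1$. Its $|\Phi|/2$ reflections therefore form
a reduced word for $w_0$, and we take $k_\pm=h/2$. In both cases the left side of~\eqref{width} is the
sum of $\bl-\ol{\mathsf w^sw_0\lambda}$ over a full period $-k_-<s\leq k_+$. This gives $h\bl$.

On the other hand,
$\deg^+\varepsilon_\lambda-\deg^-\varepsilon_\lambda=\sum_{\ha>0}d_\alpha^{-1}(\bl,\ha)\ha$. As a
function of $\bl$, this is a $W$-invariant symmetric operator with trace $|\Phi|$. So it also equals
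$h\bl$. Hence the top and the bottom exponents of $\varepsilon_\lambda c_\bl\in R$ coincide. It is
thus a monomial, and its coefficient is a unit.
\end{proof}

\begin{prop}
\label{kostant}
We have $\Wh(Q)=Z$.
\end{prop}

\begin{proof}
Let $z'\in\Wh(Q)$ and $f=\ol{z'}\in\tR$. We have to show that $f\in R^W$. The action of $z'$ on
$\kappa(V_\lambda)$ commutes with the morphisms. By~\ref{triang} it multiplies $\ol{p_\nu u_\lambda}$
by $\psi_\nu f$. Hence $\sum_\nu\varphi(\nu)c_\nu\psi_\nu(f)\in\tR$ for all $\varphi\in\CH(S_\bl)$.
The same holds with $f$ replaced by $1$.

Let $1-e^a$ be a factor of $\varepsilon_\lambda$. At the generic points of the divisor $e^a=1$ we may
take for $\varphi$ the indicator function of $\{\bl,s_a\bl\}$. So
$c_\bl(\psi_\bl f-\psi_{s_a\bl}f)$ is regular there. But $c_\bl$ has a pole by
Proposition~\ref{euler}. Therefore $\psi_\bl f=\psi_{s_a\bl}f$ on this divisor. Taking $\lambda$ large,
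we get for every $j\in J$ and every $k\geq1$
$$f=\psi_{-k\alpha_j}f\quad\text{on the divisor }e^{\ha_j}=q^{kd_{\alpha_j}}\text{ in }\on{Spec}\tR.$$

Choose coordinates $y_i\doteq K_{\varpi_i/\ell}$ with $y_i^{2\ell}=e^{\varpi_i}$. Then
$e^{\ha_j}=y_j^{4\ell}/b$, where $b$ is a monomial in the other coordinates. Fix the values of those
coordinates, and a root $b^{1/2\ell}$. The shift $\psi_{-k\alpha_j}$ multiplies $y_j$ by
$v_j^{-k/\ell}$. So $f(y_j)=f(b^{1/2\ell}/y_j)$ whenever $y_j^2=b^{1/2\ell}v_j^{k/\ell}$, and hence
identically. These involutions, for all the choices of the root, lift $s_{\alpha_j}$. They also generate
the multiplications of $y_j$ by the $2\ell$-th roots of unity. Thus $f\in R^W$.
\end{proof}

\subsection{A basis}
\label{basis}
By Proposition~\ref{kostant}, a component of minimal weight $\nu$ of a Whittaker vector lies in
$V[\nu]\otimes k_\nu Z$. In particular, the lowest component is a $Z$-linear map
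$\kappa(V_\mu)\to Z$. By Proposition~\ref{euler} it takes $\pi_\mu u_\mu\in\kappa(V_\mu)_R$ to a unit.
The same then holds for $w_0(\pi_\mu)u_\mu$, which lies in the image of $p_{w_0\bar\mu}$.

Let $\bv\in V[\nu]$. For sufficiently dominant $\mu$, and $\lambda=\nu-w_0\mu$, there is a $U$-linear
map $\jmath\colon V_\lambda\otimes V_\mu\to V$ with $\jmath(\bv_\lambda\otimes\bv_{w_0\mu})=\bv$, see
\cite[23.3]{lu}. Put
\begin{equation}
\label{mv}
m_\bv=\jmath\bigl(\bv_\lambda\otimes\delta(k_\lambda)\,w_0(\pi_\mu)u_\mu\bigr)\in\kappa(V)_R.
\end{equation}
After rescaling by a unit of $R$, it equals $\bv\otimes k_\nu$ plus components of higher weight.
By~\ref{triang} we have $\ol{m_\bv}=\bv\otimes k_\nu$.

\begin{prop}
\label{skryabin}
Let $\bv$ run through a weight basis of $V$.

a) The $m_\bv$ form a basis of $\kappa(V)_R$. The image of $p_\nu$ in $\kappa(V)_\BF$ has the basis
$p_\nu m_\bv$, where $\bv$ has average weight $\nu$.

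b) The $Z$-module $\kappa(V)$ has a basis of vectors $\mathsf au_\mu$, for morphisms
$\mathsf a\colon V_\mu\rightsquigarrow V$.

c) The natural map $Q\otimes_Z\kappa(V)\to V\otimes Q$ is an isomorphism. Here $Z=\End(Q)$ acts on
$\kappa(V)$ by composition.
\end{prop}

\begin{proof}
Part a) follows from \ref{basis} and~\ref{triang}. By~\eqref{mv} and Proposition~\ref{cap}, $m_\bv$ is
an $R$-linear combination of vectors $\mathsf au_{\lambda+\mu}$. Applying a $Z$-linear retraction
$R\to Z$, we get vectors $m'_\bv=\mathsf au_{\lambda+\mu}$ equal to $\bv\otimes k_\nu$ plus components
of higher weight. This proves b).

By the tensor identity, $V\otimes Q$ is induced from the $B_+$-module $V\otimes(B_+\cdot1)$. So the
weights of $V$ filter it, with the subquotients $Q$ generated by the vectors $\bv\otimes k_\nu$. Let
$V^\vee$ be the dual module with the evaluation $V\otimes V^\vee\to A$. Each vector $\xi$ of the dual
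basis gives, through $m'_\xi$, a homomorphism
$$V\otimes Q\to V\otimes V^\vee\otimes Q\to Q.$$
If $\xi$ has weight $-\nu$, it kills the generators whose weight is not $\leq\nu$. It takes
$\bv\otimes k_\nu$, for $\bv\in V[\nu]$, to $\xi(\bv)$ times a unit. The resulting map
$V\otimes Q\to Q^{\on{rk}V}$ is triangular with invertible diagonal. So it is an isomorphism, and c)
follows.
\end{proof}

\section{The Toda chart and its translates}
\label{sT}

We now prove parts b) and c) of Theorem~\ref{main}. The class of $[\xi,p]$ in $\CM$ depends only on
the images of $\xi$ in $V^*\otimes Q'$ and of $p$ in $V\otimes Q$. If both images are Whittaker vectors,
the class lies in $\CT$. Let $\CT'\subset\CT$ be the span of such classes. It is a subalgebra
by~\eqref{comp}. We will see in~\ref{partc} that $\CT'=\CT$.

\subsection{Admissible pairs}
\label{adm}
Let $\nu,\mu$ be dominant, and let $b\in U^{ev}$ have weight $\mu-\nu$. We call $(\nu,b)$
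{\em admissible} if $b=\xi_\nu\mathsf a\bv_\mu$ for a morphism
$\mathsf a\colon V_\mu\rightsquigarrow V^\nu$. By the universal properties of these modules, one may use
instead any modules with a highest vector and a highest covector of these weights. The operator
$[\xi_\nu,\mathsf a\bv_\mu]$ is
\begin{equation}
\label{vertex}
yx\mapsto\psi_\nu(y)\,b\,\psi_\mu(x),\qquad y\in B_-,\ x\in B_+.
\end{equation}
We put $\langle\nu,b\rangle=[u'_\nu,\mathsf au_\mu]\in\CT'$. These elements span $\CT'$, by
Proposition~\ref{skryabin}b) and its mirror. By \eqref{comp} and~\ref{mor}, the operators~\eqref{vertex}
of admissible pairs are closed under composition.

The coefficient of $\bv_\nu$ is a $Z$-linear map $\kappa(V^\nu)\to Q$, which we call the
{\em top component}. It is injective. Indeed, by the Whittaker condition, the weight covectors $\xi$ with
$(\xi\otimes1)m=0$ are stable under $\xi\mapsto\xi E_i$. The top component of $\mathsf au_\mu$ is $bk_\mu$.

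\begin{lem}
\label{admlem}
Fix $y$ and $x$ as in the definition of an even monomial. Then $(\nu,yM_\lambda x)$ is admissible if
$\lambda$, and then $\nu$, are sufficiently dominant.
\end{lem}

\begin{proof}
The entries of $L^{-1}=\Theta\bK^{-1}\sigma^{-1}\Theta'\bK'$ in the row of $\xi_\lambda$, for the module
$V^\lambda$, are
$$K_{-\lambda}\sum_s\xi_{\sigma\lambda}(x_s\bv)\,y_s\,K'_{\sigma\lambda-\beta},\qquad
\bv\in V^{\sigma\lambda}[\sigma\lambda-\beta].$$
For large $\lambda$ this weight space is dual to the degree $\beta$ part of Lusztig's form. So
$yM_\lambda$ is such an entry. For large $\nu'$ there is a highest vector in
$V^{\nu'}\otimes V^{\sigma\lambda}$ whose contraction with $\xi_{\nu'}$ is $\bv$. Using it, the morphism
$1\otimes L^{-1}$, and the covector $\xi_{\nu'}\otimes\xi_\lambda$, we see that
$(\nu'+\lambda,yM_\lambda)$ is admissible. The mirror argument treats $M_{\lambda'}x$. The
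operator~\eqref{vertex} with $b=M_{\lambda'}x$ takes $yM_\lambda$ to a unit times
$yM_{\lambda+\lambda'}x$. So it remains to compose the two operators.
\end{proof}

Let $\tR\rtimes Y$ be the algebra of the operators $\sum f_\nu\psi_\nu$ on $\tR$. It is a domain.
By~\eqref{vertex}, the action of $\CT'$ on $\tR$ is a homomorphism $\CT'\to\tR\rtimes Y$. It takes
$z\in Z$ to
\begin{equation}
\label{toda}
z+\sum_{\bar\beta>0}f_\beta\psi_{-\beta},\qquad f_\beta\in\tR.
\end{equation}
Let $\mathfrak K$ be its kernel. The next lemma says that $\mathfrak K$ vanishes on the Toda chart.

\begin{lem}
\label{chart}
Any finite subset of $\mathfrak K$ is killed on the right by an element
$\mathbf g=\langle\nu_0,M_{\lambda_0}\rangle$, where $\lambda_0\in P$ and $\nu_0-\lambda_0$ are dominant.
\end{lem}

\begin{proof}
The element $\mathbf g$ comes from the morphism $1\otimes L^{-1}$ of
$V_{\nu_0-\lambda_0}\otimes V_{\lambda_0}$. We have
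$\langle\nu,b\rangle\mathbf g\doteq\langle\nu+\nu_0,M_{\lambda_0}b\rangle$. Let $d\in\mathfrak K$. We
expand the elements $b$ occurring in $d$ into even monomials, and simplify $d\mathbf g$ in three steps.
Only finitely many pairs occur in the process, and they are all shifted by $(\nu_0,\lambda_0)$. So by
Lemma~\ref{admlem} we can make all of them admissible.

First, let $x\in U^+_\beta$. Comparing the top components and using Lemma~\ref{lattice}, we get
$$\langle\nu,yM_\lambda x\rangle\in A\,\langle\nu,yM_{\theta(\lambda,\beta)}\rangle.$$
The left side vanishes if $\beta\notin\BN\alpha_J$, and the coefficient is a unit if $x=1$. Second, by
the mirror argument,
$$\langle\nu,yM_\lambda\rangle\in A\,\langle\nu+\wt(yM_\lambda),M_{\lambda'}\rangle
\quad\text{for some }\lambda'\in P.$$
So we are left with the elements $\langle\nu,M_\lambda\rangle$, $\lambda\in P$. Third, given
$\lambda_1\in X$, choose $\lambda_2\in\lambda_1+P$ with $\theta(\lambda_2,0)=\lambda$. Applying both rules
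to $\langle\nu,M_{\lambda_2}\rangle$, we get
$\langle\nu,M_\lambda\rangle\doteq\langle\nu+\sigma\lambda_1-\lambda_1,M_{\lambda'}\rangle$.

Hence $d\mathbf g$ is an $A$-linear combination of elements $\langle\nu,M_\lambda\rangle$,
$\lambda\in P$, in which $\nu$ is determined by $\bar\nu$. Such an element acts on $\tR$ as
$e^{-\lambda}\psi_\nu$ times a unit and a monomial depending only on $\nu$. These operators are linearly
independent. Since $d\mathbf g$ acts by zero, it vanishes.
\end{proof}

\subsection{Cap products}
\label{capD}
For $\varphi\in\CH$ put $\varphi\cap[\xi,p]=[\xi,\varphi_Vp]\in D_R$. On any finite set of modules $V$ we
have an identity $r\varphi_V=\sum r_s\delta_V(z_s)$, with $r,r_s\in R$, $r\neq0$, and $z_s\in Z$. So
$r(\varphi\cap d)=\sum r_s\,dz_s$. Since $D_R$ has no $R$-torsion, we get a well defined action of $\CH$
on $D_R$. It commutes with the left multiplications by $\sfl_x$ and $\sfr_x$, so it descends to $\CM_R$.
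It preserves $\CT'_R$. It also preserves $\mathfrak K_R$, since $\tR\rtimes Y$ has no $Z$-torsion. For a
dominant $\lambda\in X$ put
$$t^\lambda=\pi_\lambda\cap\langle\lambda,1\rangle=[u'_\lambda,\pi_\lambda u_\lambda]\in\CT'_R.$$

\begin{lem}
\label{generate}
We have $Rt^\lambda D=\CM_R$.
\end{lem}

\begin{proof}
Let $V=V_\lambda$. The projector $p_\bl$ has rank one on $\kappa(V)_\BF$, and the lowest component of
$\pi_\lambda u_\lambda$ is a unit. So $\pi_\lambda\kappa(V)_R=R\pi_\lambda u_\lambda$. By
Proposition~\ref{skryabin}c), the vector $\pi_\lambda u_\lambda$ generates $\pi_\lambda(V\otimes Q_R)$.
Hence $Rt^\lambda D$ contains $[u'_\lambda\pi_\lambda,p]$ for every $p$.

Let $x_i$ be the entries of $u'_\lambda\pi_\lambda$ in a weight basis, and let $f_{ij}$ be the matrix
coefficients of $V$. We have shown that $\sum_i\sfl_{x_i}\partial_{f_{ij}}\in Rt^\lambda D$ for all $j$.
The matrix $(\partial_{f_{ij}})$ is invertible over $D$ by the antipode axiom. So each $\sfl_{x_i}$ lies
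in $Rt^\lambda D$. By the mirror of~\ref{basis}, the lowest entry is congruent modulo $\fI_-U_\sigma$ to a
Cartan monomial times a unit of $R$. The corresponding operator is invertible.
\end{proof}

\begin{prop}
\label{faithful}
We have $\mathfrak K=0$.
\end{prop}

\begin{proof}
Let $d\in\mathfrak K$ be a coefficient of $V$. The $R$-module $\CH\cap d\subset\mathfrak K_R$ is finitely
generated. By Lemma~\ref{chart} we have $(\CH\cap d)\mathbf g=0$, where $\mathbf g$ is a coefficient of
$V'=V_{\nu_0-\lambda_0}\otimes V_{\lambda_0}$. Choose a saturated $S$ containing the average weights of
$V$, $V'$ and $V'\otimes V$, and a saturated $S'$ containing $S$ and $S-S$. We claim that
\begin{equation}
\label{hopf}
d\,(\varphi\cap\mathbf g)=0\qquad\text{for all }\varphi\in\CH(S')^W.
\end{equation}

Write $\varphi_{V'}$ as a combination of elements of $\delta_{V'}(Z)$ over $\Frac Z$, and apply
$\delta_V$. This gives
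$$\delta_V(\varphi_{V'})=\sum_{\mu,\nu}\Psi(\mu,\nu)\,(1\otimes p_\mu)\,p_\nu,\qquad
\Psi(\mu,\nu)=\tau^\mu\bigl(\varphi(\nu-\mu)\bigr),$$
where $p_\mu$ refers to $V$ and $p_\nu$ to $V'\otimes V$. Let us check that
$\Psi\in\CH(S)\otimes_R\CH(S)$. The congruences in the variable $\nu$ follow from those for $\varphi$.
For $a=(\ha,k)$ let $s_a$ act on $R$ by $\tau^{k\ba}s_\alpha$. This involution is trivial modulo $1-e^a$,
and it inverts $e^a$. The $W$-invariance of $\varphi$ gives $\Psi(s_a\mu,s_a\nu)=s_a\Psi(\mu,\nu)$, whence
the congruences in $\mu$. Moreover, the second difference
$$\Psi(\mu,\nu)-\Psi(\mu,s_a\nu)-\Psi(s_a\mu,\nu)+\Psi(s_a\mu,s_a\nu)$$
has the form $f+s_af$ with $f$ divisible by $1-e^a$. So it is divisible by $(1-e^a)^2$. Thus
$\Psi(\mu,\cdot)-\Psi(s_a\mu,\cdot)$ lies in $(1-e^a)\CH(S)$. As $\CH(S)$ is free, we get
$\Psi=\sum\varphi'_s\otimes\varphi_s$. Now~\eqref{comp} yields
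$$d\,(\varphi\cap\mathbf g)=\sum_s\varphi_s\cap\bigl((\varphi'_s\cap d)\,\mathbf g\bigr)=0,$$
which is~\eqref{hopf}.

By (K2), the $R$-span of the elements $\varphi\cap\mathbf g$ contains $\pi_{\nu_0}\cap\mathbf g$. The
automorphism $1\otimes L^{-1}$ of $\kappa(V')_R$ preserves the line cut out by $p_{\bar\nu_0}$, so it acts
on this line by a unit of $R$. Hence $\pi_{\nu_0}\cap\mathbf g\in R^\times t^{\nu_0}$. By
Lemma~\ref{generate} and faithful flatness, the elements $\varphi\cap\mathbf g$ generate the $D$-module
$\CM$. The endomorphism $d$ of $\CM$ kills them, so $d=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}b) and c)}
\label{partc}
We first show that $Q$ is flat. Grade $U_\sigma$ by the weight together with the grading of~\ref{mor}.
Then $Q$ is graded by the quotient of the grading group by the degrees of the $e_j$, $j\in J$, and of the
$K_\zeta$. These elements act on $1\in Q$ by units. So any finite subset of a graded component of $Q$ lies
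in the span of finitely many vectors $kb_s\cdot1$, where $k$ is a Cartan monomial, and the $b_s$ are even
monomials of the same weight. By Lemma~\ref{admlem}, for suitable $\lambda,\mu,\nu$ all the
$M_\lambda b_sk_\mu\doteq M_\lambda k_\mu b_s$ are top components of elements of $\kappa(V^\nu)$. So our
finite subset lies in a $Z$-submodule of $Q$ isomorphic to the free module $\kappa(V^\nu)$. By Lazard's
criterion $Q$ is flat, and so is $Q'$. Note also that the inclusion $Z\subset Q$ has a $Z$-linear
retraction $Q\to\ol Q\to\tR\to Z$.

Consider the homomorphism of $U_\sigma$-bimodules
$$\CT'\otimes_ZQ'\otimes_ZQ\to\CM,\qquad d\otimes x\otimes y\mapsto d\,\sfl_x\sfr_y.$$
It is onto by Proposition~\ref{skryabin}c) and its mirror. By Proposition~\ref{faithful} the algebra
$\CT'$ is a domain, so by flatness the source has no $Z$-torsion. By Proposition~\ref{kostant}, the
two-sided Whittaker vectors of the source lie in $\CT'\otimes_Z\Frac Z$. Applying the retractions, we see
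that they are exactly the elements of $\CT'$.

It remains to see that a nonzero kernel would contain a nonzero two-sided Whittaker vector. Extend the
scalars to $\Frac A$, and filter $Q$ by the height in $U^-$. Let $y\in U^-_{-\beta}$, and let $k$ be a
Cartan monomial. By~\eqref{rel}, modulo lower terms $yk\cdot1$ is an eigenvector of $\CN_+$. Its eigenvalue
is that of $kk_\nu^{-1}K_\nu\cdot1$, where $\nu=-\sigma^{-1}\beta$. So the source has an exhaustive
filtration whose subquotients are sums of characters conjugate to $\chi_+$ by Cartan monomials. Therefore
every nonzero submodule contains a Whittaker vector for $\CN_+$. We then repeat the argument for $\CN_-$ in
the space of such vectors.

So our homomorphism is an isomorphism, and $\CT=\CT'$. This proves c), and b) is now
Proposition~\ref{faithful}. \qed

\section{Whittaker reduction and $K$-theory}
\label{sK}

It remains to prove Theorem~\ref{main}a).

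\subsection{Localization}
Put $\CB=\CT_\BF\supset\CT_R$. The projectors $p_\nu$ give a decomposition
$\CB=\bigoplus_{\nu\in Y}\CB_\nu$, where $bz=\tau^\nu(z)b$ for $b\in\CB_\nu$ and $z\in Z$. The rule
$b\cdot(f\otimes d)=\tau^\nu(f)\,bd$, for $b\in\CB_\nu$, makes $\CB$ a $Y$-graded algebra. The group $W$
acts on it by automorphisms, through $\BF$. By (K2) we have $\CT=\CT_R^W$. The submodule $\CT_R$ is stable
under the Demazure operators, since they are $Z$-linear endomorphisms of $R$. It is also stable under the
left multiplication by its homogeneous elements.

We have $\langle\lambda,1\rangle\langle\mu,1\rangle\doteq\langle\lambda+\mu,1\rangle$ and
$\varepsilon_{\lambda+\mu}=\varepsilon_\lambda\tau^\bl(\varepsilon_\mu)$. Hence
\begin{equation}
\label{mult}
t^\lambda t^\mu\doteq t^{\lambda+\mu},
\end{equation}
and the $t^\lambda$ commute up to powers of $v$.

\begin{lem}
\label{lines}
The elements $t^\lambda$ are invertible in $\CB$, with the inverses in $\CT_R$. For every $\nu\in Y$ the
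$R$-module $\CT_R\cap\CB_\nu$ is free of rank one, and it is generated by a monomial in the
$(t^\lambda)^{\pm1}$.
\end{lem}

\begin{proof}
We first show that $\dim\CB_\nu\leq1$. Let $\CB(V)$ be the span of the classes $[\xi,m]$ with
$\xi\in\kappa'(V)$ and $m\in\kappa(V)$. By Proposition~\ref{skryabin}a) and its mirror, the components of
$\CB(V_\lambda)$ of degrees $\bl$ and $w_0\bl$ are $\BF t^\lambda$ and $\BF w_0(t^\lambda)$. The morphism
$L$ gives $\CB(V_\lambda)=\CB(V_{\sigma\lambda})$. Together with~\eqref{mult}, this shows that
$\BF t^\lambda$ depends only on $\bl$.

The space $\CB_\nu$ is spanned by the degree $\nu$ components of the classes $[\xi,m_\bv]$, where $\bv$ has
average weight $\nu$. For finitely many $\bv$ we can use the same $\mu$ in~\eqref{mv}. By the mirror of
Proposition~\ref{skryabin}c), the covector $\xi\jmath$ is a sum of covectors $\xi_2\,\delta_{V_\mu}(\xi_1)$,
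with $\xi_1\in\kappa'(V_\lambda)$ and $\xi_2\in\kappa'(V_\mu)$. So~\eqref{comp} gives
$$[\xi,m_\bv]=\sum[\xi_2,w_0(\pi_\mu)u_\mu]\,[\xi_1,u_\lambda].$$
The component of degree $\nu$ of this element lies in $\BF w_0(t^\mu)t^\lambda$, and $\bl=\nu-w_0\bar\mu$
does not depend on $\bv$. So $\dim\CB_\nu\leq1$, and $\CB_0=\BF$.

Apply the retractions $Q,Q'\to Z$ to Lemma~\ref{generate}, using Theorem~\ref{main}c). We get
$t^\lambda\CT_R=\CT_R$. So $t^\lambda$ has a right inverse in $\CT_R$. The component $b$ of degree $-\bl$ of
this inverse is again a right inverse, and $bt^\lambda$ is a nonzero idempotent of $\BF$. Hence $t^\lambda$
is invertible in $\CB$, and its inverse lies in $\CT_R$.

It remains to show that $\CT_R\cap\BF=R$, or equivalently that $\CT\cap\Frac Z=Z$. Suppose $z_2d=z_1$, with
$z_1,z_2\in Z$ nonzero and $d\in\CT$. Compare the leading terms in $\tR\rtimes Y$, using~\eqref{toda}. We
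find that $z_1/z_2\in\tR\cap\Frac Z=Z$.
\end{proof}

\subsection{The action of the Weyl group}
Let $\Gamma$ be the group generated by $R^\times$ and the $t^\lambda$. It is $W$-stable by
Lemma~\ref{lines}. The quotient $\Gamma/A^\times$ is a lattice, which we write additively. Its basis consists
of the $\varpi_i$ and of $t_i=t^{\omega_i}$, $i\in J$. For $j\neq i$ the reflection $s_j=s_{\alpha_j}$ fixes
$e^{\varpi_i}$ and $t_i$, since it fixes $\varepsilon_{\omega_i}$. Write
$$\ha_j=\sum_ia_{ij}\varpi_i,\qquad\ba_j=\sum_ia'_{ij}\bar\omega_i,\qquad
b_j:=t_j-s_jt_j=\sum_ia'_{ij}t_i+\sum_in_{ij}\varpi_i.$$
From $s_jb_j=-b_j$ we get $n_{jj}=0$. If $a_{ij}=0$, then $s_ib_j=b_j$, and so $n_{ij}=0$.

The exponents of $v$ in the commutators define a $W$-invariant skew form $\Omega$ on $\Gamma/A^\times$. By
invariance, $b_j$ is orthogonal to $t_i$ and $\varpi_i$ for $i\neq j$. Since $\Omega(b_j,b_j)=0$, it is
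orthogonal to $t_j$ as well. Thus $\Omega(b_j,b_i)=n_{ji}\Omega(b_j,\varpi_j)$, where
$\Omega(b_j,\varpi_j)\neq0$. In particular, $n_{ij}=0$ iff $n_{ji}=0$.

Replacing each $t_j$ by $t_j+r_j\varpi_j$, with $r_j\in\BZ$, preserves all these properties. It adds
$r_ja_{ij}-r_ia'_{ij}$ to $n_{ij}$. The Dynkin diagram of $W$ is a tree with at most one multiple edge, and the
ends of that edge can be named so that $a_{ij}=-1$. Starting from that edge, if there is one, and moving along
the tree, we choose the $r_j$ so that all the $n_{ij}$ vanish. Now the $b_j$ span a sublattice of finite index
in $\sum\BZ t_i$, and they are orthogonal to all the $t_i$. So the new $t_i$ commute.

We denote them by $\tau^{\bar\omega_i}$. Then $\CB=\BF\rtimes Y$ as an algebra, and
$$s_j(\tau^{\bar\omega_i})=\tau^{\bar\omega_i}\ \ (i\neq j),\qquad
s_j(\tau^{\bar\omega_j})=C_j\tau^{s_j\bar\omega_j},\qquad C_j\in A^\times.$$
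After adjoining roots of the $C_j$, we can rescale the $\tau^\nu$ by a character of $Y$ to get $C_j=1$.

We can also achieve $C_j=1$ over $A$ itself, by changing $\chi_+$. The conjugation by the operators
$\sfr_{K'_\mu}$ grades $D$ by a lattice in $X_\BQ$. Let $\vartheta$ be a $\sigma$-invariant character of a
sufficiently large lattice, with values in a finite free extension of $A$, such that
$\vartheta(\alpha_j)\in A^\times$. Over this extension it defines an automorphism of $D$. The automorphism
fixes $\sfl(U_\sigma)$ and the $\sfr_{K_\zeta}$. It multiplies $\sfr_{e_j}$ by $\vartheta(\alpha_j)$, and
$\langle\lambda,1\rangle$ by $\vartheta(\lambda)^{\pm1}$. So it identifies the reductions for the values
$\chi_j$ and $\vartheta(\alpha_j)^{-1}\chi_j$, and it rescales $\tau^\nu$ by $\vartheta(\nu)^{\pm1}$. Therefore
multiplying $\chi_j$ by a unit multiplies $C_j$ by this unit or by its inverse, and does not change the other
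$C_i$. We choose the $\chi_j$ so that all $C_j=1$.

In either case we now have $\CB=\BF\rtimes Y$ with the standard action of $W$, and
$\CT_R\cap\BF\tau^\nu=R\tau^\nu$.

\subsection{End of the proof of Theorem~\ref{main}a)}
The module $\CT_R$ contains $1$. It is stable under the $\tau^\nu$ and the Demazure operators. So
$\CT_R\supset\CK_T$ by (K1).

Conversely, let $b=\sum b_\nu\tau^\nu\in\CT_R$ be supported on a saturated set $S$. By~\ref{capD} we have
$\sum\varphi(\nu)b_\nu\tau^\nu\in\CT_R$ for all $\varphi\in\CH(S)$. Localize at a prime $\mathfrak p\subset R$
of height one, and fix $\nu\in S$. Suppose first that there is no $a$ with $1-e^a\in\mathfrak p$ and
$s_a\nu\in S\setminus\{\nu\}$. Then we can take for $\varphi$ the indicator function of $\nu$, and we get
$b_\nu\in R_{\mathfrak p}$.

Otherwise put $\nu'=s_a\nu$. Taking for $\varphi$ the indicator function of $\nu$ times $1-e^a$, we get
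$(1-e^a)b_\nu\in R_{\mathfrak p}$. Taking the indicator function of $\{\nu,\nu'\}$, we get
$b_\nu\tau^\nu+b_{\nu'}\tau^{\nu'}\in(\CT_R)_{\mathfrak p}$. We subtract the element
$b_\nu(\tau^\nu-\tau^{\nu'})$ of $(\CK_T)_{\mathfrak p}$, and conclude that
$b_\nu+b_{\nu'}\in R_{\mathfrak p}$.

These are the conditions defining $\CK_T$. Hence $\CT_R=\CK_T$. Taking the $W$-invariants, we obtain
$\CT=\CK$. \qed

\end{document}
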